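# BETTI NUMBERS OF SINGULAR VARIETIES AND CHARACTERISTIC CYCLES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex affine variety of degree $d$ satisfies $\tilde b_i\le (d-1)^{i+1}$ for all $i$, whatever its dimension, codimension and singularities. More generally, Bézout's inequality extends, with the best possible constants, from the number of connected components of an intersection to all its Betti numbers. The proof compares a variety with the hypersurface obtained from it by a general projection. The discrepancy is controlled by the vanishing cycles of this hypersurface, through the description of its characteristic cycle used by Parusiński and Pragacz. We also treat the case of equality, and deduce a Plücker inequality and a bound on the total Betti number for arbitrary projective varieties.

## Introduction and statement of the main result

Let $X\subset\mathbb C^N$ be a nonempty closed algebraic set. Its *degree* is the sum of the degrees of its irreducible components, of all dimensions. We write $b_i$ and $\tilde b_i$ for the ordinary and reduced Betti numbers with rational coefficients. For positive integers $d_1,\dots,d_r$, define numbers $\beta_i=\beta_i(d_1,\dots,d_r)$ by
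$$
1+\sum_{i\ge0}\beta_i\,t^{i+1}=\frac1{1+t}\Bigl(1+t\prod_{a=1}^r\frac{d_a}{1-(d_a-1)t}\Bigr).\tag{1}
$$
Thus $\beta_0=d_1\cdots d_r-1$, and $\beta_i(d)=(d-1)^{i+1}$.

**Example 0.1.** The intersection of $r$ general hypersurfaces of degrees $d_1,\dots,d_r$ in $\mathbb C^{i+r}$ has the homotopy type of a bouquet of $\beta_i(d_1,\dots,d_r)$ spheres of dimension $i$ (see [G-H]).

Our main result says that no intersection of varieties of these degrees has a larger $i$-th Betti number.

**Theorem 0.2.** *Let $X_1,\dots,X_r\subset\mathbb C^N$ be nonempty closed algebraic sets of degrees $d_1,\dots,d_r$. Then, for every $i\ge0$,*
$$
\tilde b_i(X_1\cap\dots\cap X_r)\le\beta_i(d_1,\dots,d_r).\tag{2}
$$
*In particular, every closed algebraic set $X\subset\mathbb C^N$ of degree $d\ge 1$ satisfies*
$$
\tilde b_i(X)\le(d-1)^{i+1}.\tag{3}
$$

For $i=0$, (2) is Bézout's inequality for the number of connected components [F, Chapter 8]. For higher Betti numbers, most earlier bounds depend on $N$ and on the degrees of defining equations; see Milnor [Mi], Thom [T], Katz [Ka] and Zhang [Zh]. Asymptotically optimal bounds were obtained for hypersurfaces and complete intersections in [M-P-T] and [W-Z]. Hypersurface sections of a fixed singular variety are treated in [P-Z-Z].

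For *smooth* projective varieties of dimension $n$ and degree $d$, bounds of order $d^{n+1}$ on the total Betti number are due to Laszlo–Viterbo [L-V] and, with leading coefficient $1$, to Kharlamov [Kh] and Zak [Za]. Basu and Parusiński's co-question is not at issue here; the problem of bounding Betti numbers of singular sets by degree and dimension alone is raised by Basu and Parida [B-P, §6]. In (3) even the dimension has disappeared.

For projective varieties we obtain the following. Here $\delta_j$ denotes the degree of the polar variety of codimension $j$, and $\tilde b_{-1}(\emptyset)=1$.

**Theorem 0.3.** *Let $X\subset\mathbb P^N$ be a nonempty closed algebraic set of dimension $n$ and degree $d$.*

(i) *We have $b_i(X)\le d^{i+1}$ for all $i$, and $\sum_ib_i(X)\le d^{n+1}+n$.*

(ii) *Let $\{S\}$ be an algebraic Whitney stratification of $X$ with connected strata, and let $L_S$ be the complex link of $S$. Then, for all $i\ge 0$,*
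$$
\sum_S\sum_{j\ge0}\tilde b_{i-j-1}(L_S)\,\delta_j(\overline S)\le d(d-1)^i .
$$

We also show that, for $d\ge2$, equality in (3) for a single $i\ge1$ forces $X$ to be an irreducible hypersurface in an affine subspace (Theorem 5.1).

The difficulty is that the constant sheaf of a singular variety need not be a shifted perverse sheaf, so hyperplane sections lose cohomology. We measure a complex by the polar degrees of the characteristic cycles of all its perverse cohomology sheaves. For a hypersurface, the formulas of Parusiński and Pragacz [P-P] show that this measure falls short of its value in the smooth case by a term given by the vanishing cycles.

We project $X$ onto a hypersurface and prove that this deficit pays for the whole non-perverse part of $\mathbb Q_X$. Two facts make this possible. The non-perverse part is controlled by *pairs* of points alone (Section 4), and these pairs may be counted without their order (Section 3). Both facts use rational coefficients; we claim nothing about torsion or about positive characteristic.

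## 1. Conic complexes and their polar polynomials

Complexes are bounded and algebraically constructible, with coefficients in $\mathbb Q$. Functors are derived, and complexes on closed subsets are extended by zero. For the standard facts on perverse sheaves, nearby cycles and characteristic cycles we refer to [B-B-D], [K-S] and [M-S].

Let $U$ be a complex vector space. A *cone* is a nonempty closed $\mathbb C^*$-invariant algebraic subset of $U$. A complex on $U$ is *conic* if it is constructible for a Whitney stratification with $\mathbb C^*$-invariant strata. A conic perverse sheaf $G$ has a characteristic cycle
$$
\operatorname{Ch}(G)=\sum_Zm_Z(G)\,T^\vee_ZU,\qquad m_Z(G)\ge0,
$$
where $Z$ runs over irreducible cones and $T_Z^\vee U\subset U\times U^\vee$ is the conormal space. This cycle depends linearly on the function $x\mapsto\chi(G_x)$, and it is multiplicative for external products.

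Let $\Lambda$ be a cycle in $U\times U^\vee$ that is invariant under the scalings of both factors. Its multidegree, or equivariant class, is a homogeneous polynomial in the weights of the two factors. We set these weights equal to $t$ and $1$ respectively, and call the result $\delta(\Lambda)$. It has nonnegative coefficients if $\Lambda$ is effective, and it is multiplicative for products. Taking the divisor of a function of bidegree $(a,b)$ multiplies it by $at+b$. Moreover,
$$
\delta(T^\vee_ZU)=t^{\operatorname{codim}Z}\sum_j\delta_j(Z)\,t^j,
$$
where the $\delta_j(Z)$ are the polar degrees of $\mathbb PZ$. For $Z=\{0\}$ the sum is $1$.

Define the *polar polynomial* of a conic complex $K$ to be the Laurent polynomial
$$
\|K\|=\sum_kt^{k-\dim U}\delta\bigl(\operatorname{Ch}({}^pH^kK)\bigr)
=\sum_{k,Z,j}m_Z({}^pH^kK)\,\delta_j(Z)\,t^{k-\dim Z+j}.\tag{4}
$$
For instance, $\|\mathbb Q_U\|=1$. If $K$ is supported at the origin, then $\|K\|$ is the Poincaré polynomial of its stalk. One may regard $\|K\|$ as a graded relative of the complexity of [S-F-F-K]. Polar degrees were used to bound the Betti numbers of hypersurface complements in [D-P] and [H].

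For Laurent series in $t$, we write $a\le b$ if this holds coefficientwise, and
$$
a\preceq b\quad\text{if}\quad \frac a{1+t}\le\frac b{1+t}.
$$
The second relation, which is that of the strong Morse inequalities, implies the first. Both are preserved by addition and by multiplication by a series $\ge0$.

**Lemma 1.1.** (i) *The polar polynomial is additive on direct sums and on short exact sequences of perverse sheaves, and $\|K[-1]\|=t\|K\|$.*

(ii) *A distinguished triangle $K'\to K\to K''$ gives $\|K\|\preceq\|K'\|+\|K''\|$.*

(iii) *We have $\|K\boxtimes K'\|=\|K\|\,\|K'\|$. In particular, $\|K\|$ is unchanged by a linear embedding of $U$.*

*Proof.* Assertions (i) and (iii) follow from the properties above. In (ii), the long exact sequence of perverse cohomology shows that the image of each connecting map is counted twice on the right, in consecutive degrees, and not on the left. Everything else is counted once on each side. ∎

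## 2. Nearby and vanishing cycles of a homogeneous polynomial

Let $f$ be a nonzero homogeneous polynomial of degree $e\ge1$ on $U$. Let $i$ and $j$ be the inclusions of $\{f=0\}$ and of its complement. We have triangles
$$
j_!j^*K\to K\to i^*K,\qquad i^*K\to\psi_fK\to\phi_fK,\tag{5}
$$
and the functors $j_!j^*$, $\psi_f[-1]$, $\phi_f[-1]$ are exact for the perverse $t$-structure.

For an irreducible cone $Z\not\subset\{f=0\}$, consider the *relative conormal space*
$$
W_Z=\operatorname{Closure}\bigl\{(x,\xi+s\,df(x))\ \big|\ (x,\xi)\in T_Z^\vee U,\ f(x)\ne0,\ s\in\mathbb C\bigr\}.
$$
It is irreducible of dimension $\dim U+1$ and invariant under both scalings. Put $\sigma(x,\xi)=\xi(x)$. For a conic perverse sheaf $G$, the theorems of Ginsburg [Gi, 3.2 and 5.5] (see also [B-M-M]) give
$$
\begin{aligned}
\operatorname{Ch}(\psi_fG[-1])&=\sum m_Z(G)\operatorname{div}(f|W_Z),\\
\operatorname{Ch}(j_!j^*G)&=\sum m_Z(G)\operatorname{div}(\sigma|W_Z),
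\end{aligned}\tag{6}
$$
where the sums run over $Z\not\subset\{f=0\}$. The second formula is usually stated with $\lim_{s\to0}(T_Z^\vee U+s\,d\log f)$ in place of $\operatorname{div}(\sigma|W_Z)$. The two agree: $\sigma$ vanishes on $T_Z^\vee U$, so by Euler's identity the total space of this family is $W_Z$, with parameter $s=\sigma/e$.

**Proposition 2.1.** *For every conic complex $K$ there is a Laurent polynomial $\mu\ge0$ such that*
$$
\|j_!j^*K\|=(1+t)\mu,\qquad\|\psi_fK\|=e\mu,\qquad\|K\|-t\|\phi_fK\|=(1-(e-1)t)\,\mu .
$$

*Proof.* By exactness we may assume that $K=G$ is perverse. Put $\mu=t^{-\dim U}\sum m_Z(G)\delta(W_Z)$. Since $\sigma$ and $f$ have bidegrees $(1,1)$ and $(e,0)$, the first two equalities follow from (6). By (5),
$$
\operatorname{Ch}(j_!j^*G)-\operatorname{Ch}(G)=\operatorname{Ch}(\psi_fG[-1])-\operatorname{Ch}(\phi_fG[-1]),
$$
which gives the third. ∎

For a nonzero linear form $\ell$ we obtain
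$$
\|K\|=\|\psi_\ell K\|+t\,\|\phi_\ell K\|.\tag{7}
$$
No genericity of $\ell$ is required.

**Corollary 2.2.** *Let $K$ and $K'$ be conic complexes on $U$.*

(i) *If $i$ is the inclusion of a linear subspace, then $\|i^*K\|\preceq\|K\|$. In particular, the Poincaré polynomial of the stalk $K_0$ is $\preceq\|K\|$.*

(ii) *We have $\|K\otimes K'\|\preceq\|K\|\,\|K'\|$.*

(iii) *If a linear map $\rho$ is finite on the support of $K$, then $\|\rho_*K\|=\|K\|$.*

(iv) *If $K_0=0$, then for every nonzero linear form $\ell$,*
$$
\sum_k\dim H^k(\ell^{-1}(1),K)\,t^k\le\frac{\|K\|}{1+t}.
$$

*Proof.* For a hyperplane, (i) follows from (5) and (7), and the general case follows by iteration. For (ii), restrict $K\boxtimes K'$ to the diagonal.

For (iii), use induction on the dimension of the linear span of $\rho(\operatorname{Supp}K)$. If it is zero, then $K$ is supported at the origin. Otherwise choose a form $\ell$ that does not vanish on this span, and apply (7) to $\ell$ and to $\ell\circ\rho$. The claim follows because nearby and vanishing cycles commute with proper direct images.

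For (iv), let $B$ denote the left-hand side. Since $K$ is conic, $B$ is the Poincaré polynomial of $(\psi_\ell K)_0$, and this stalk equals $(\phi_\ell K)_0$. By (i) and (7), $(1+t)B\preceq\|K\|$. ∎

The next lemma is a variant of [P-P, Proposition 2.2].

**Lemma 2.3.** *Let $G$ be a conic perverse sheaf, and let $f=\ell$ be linear.*

(i) *For every $Z\subset\{\ell=0\}$, we have $m_Z(j_!j^*G)\le m_Z(\psi_\ell G[-1])$.*

(ii) *The polynomial $\|\psi_\ell G\|$ is at most the contribution to $\|G\|$ of the cones $Z\not\subset\{\ell=0\}$.*

*Proof.* The group $\mathbb C$ acts on each $W_Z$ by $\xi\mapsto\xi+c\,d\ell$, and this changes $\sigma$ into $\sigma+c\ell$. The group is connected, so it preserves every prime divisor of the normalization of $W_Z$ lying over $\{\ell=0\}$. Along such a divisor, $\sigma$ and $\sigma+\ell$ therefore have the same order, whence $\operatorname{ord}\ell\ge\operatorname{ord}\sigma$. Thus
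$$
\operatorname{div}(\sigma|W_Z)\le T_Z^\vee U+\operatorname{div}(\ell|W_Z).
$$
Together with (6), this gives (i). Taking multidegrees gives $\delta(W_Z)\le\delta(T_Z^\vee U)$, and hence (ii). ∎

For an irreducible variety $X$ of dimension $n$, let $I_X$ denote the intersection complex, normalized so that $I_X[n]$ is perverse. It comes with a unit map $\mathbb Q_X\to I_X$.

**Proposition 2.4.** *Let $X'=\{f=0\}\subset\mathbb C^{n+1}$, where $f$ is irreducible and homogeneous of degree $d$. Let $A$ be the mapping cone of $\mathbb Q_{X'}\to I_{X'}$. Then $A[n-1]$ is perverse, and there is a polynomial $\mu\ge0$ such that*
$$
1+t\|I_{X'}\|+t^2\|A\|=(1+t)\mu,\qquad
\mu+\frac{t^2\|A\|}{1-(d-1)t}\le\frac1{1-(d-1)t}.\tag{8}
$$

*Proof.* The sheaf $\mathbb Q_{X'}[n]$ is perverse and surjects onto the simple object $I_{X'}[n]$, with kernel $A[n-1]$. Also, $j_!\mathbb Q[n+1]$ is an extension of $\mathbb Q_{\mathbb C^{n+1}}[n+1]$ by $\mathbb Q_{X'}[n]$. Proposition 2.1, applied to the constant sheaf, now gives the equality in (8), together with
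$$
\mu+\frac{t\,\|\phi_f\mathbb Q\|}{1-(d-1)t}=\frac1{1-(d-1)t}.\tag{9}
$$
It remains to show that $t\|A\|\le\|\phi_f\mathbb Q\|$. By [P-P, Theorem 2.3],
$$
\operatorname{Ch}(\mathbb Q_{X'}[n])=\sum n_a\,T^\vee_{C_a}\mathbb C^{n+1},\qquad
\operatorname{Ch}(\phi_f\mathbb Q[n])=\sum p_a\,T^\vee_{C_a}\mathbb C^{n+1}.
$$
Here $a$ indexes the components of the total transform of $X'$ in the blow-up of the Jacobian ideal, and $C_a$ is the image of the $a$-th component. The numbers $n_a$ and $p_a$ are the multiplicities along that component of the ideal of $C_a$ and of the Jacobian ideal.

If $C_a\ne X'$, then $C_a\subset\operatorname{Sing}X'$, so $n_a\le p_a$. If $C_a=X'$, then $n_a=1$, and this term belongs to $\operatorname{Ch}(I_{X'}[n])$. Hence $\operatorname{Ch}(A[n-1])\le\operatorname{Ch}(\phi_f\mathbb Q[n])$. ∎

**Remark 2.5.** Equality (9) is a numerical form, for cones, of the formula of [P-P] for the Milnor class. It is also Massey's Plücker formula for Lê numbers [Ma]. Note that $\|A\|$ has no negative powers of $t$, because $\dim\operatorname{Supp}A\le n-1$.

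## 3. Double points of a general projection

Let $X\subsetneq U$ be an irreducible cone of dimension $n\ge1$ and degree $d$. Fix a Whitney stratification $\mathcal S$ of $X$ with connected $\mathbb C^*$-invariant strata, and let $S_0$ be the open stratum. Let $p:U\to\mathbb C^{n+1}$ be a general linear surjection, with kernel $V$. Then $X\cap V=\{0\}$, so $p$ is finite on $X$. It has the following further properties.

(a) For $S,S'\in\mathcal S$, the pairs $(x,x')\in S\times S'$ with $x\ne x'$ and $p(x)=p(x')$ form a set of dimension at most $\dim S+\dim S'-n-1$.

(b) A general point $x$ of any stratum is the only point of $X$ in its fibre, and the tangent cone $C_xX$ meets $V$ only in $0$.

(c) Outside a subset of $p(X)$ of dimension at most $n-2$, every fibre of $p|_X$ with more than one point consists of exactly two points of $S_0$.

Indeed, (a) holds because $p(x-x')=0$ imposes $n+1$ conditions on $p$. Property (b) follows from (a) and from $\dim C_xX=n$. Property (c) is trivial for $n=1$. For $n\ge2$, restrict over a general three-dimensional subspace of $\mathbb C^{n+1}$. One obtains a general plane projection of an irreducible projective curve, whose fibres have at most two points by the trisecant lemma. Together with (a), this gives (c).

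Thus $p$ maps $X$ birationally onto a hypersurface $X'$ of degree $d$. Writing $I=I_X$, we have $p_*I=I_{X'}$.

Let $D=X\times_{X'}X$. We write its points as $(u+v,u-v)$, and so regard $D$ as a cone in $U\oplus V$. The exchange of the two points is the involution $\iota(u,v)=(u,-v)$, and $D\cap U=X$. The projection $\rho:U\oplus V\to U$ is finite on $D$. For an $\iota$-equivariant complex $G$ supported on $D$, write
$$
\rho_*G=G^+\oplus G^-
$$
for the decomposition into invariant and alternating parts. Alternating parts on multiple point spaces were used to study images of maps by Goryunov and Mond [G-M].

**Lemma 3.1.** *If $G$ is a perverse sheaf supported on $D$ and $S\in\mathcal S$, then $m_{\overline S}(\rho_*G)=m_{\overline S}(G)$.*

*Proof.* Let $x$ be a general point of $S$. By (b), $x$ is the only point of $D$ in $\rho^{-1}(x)$. Moreover $C_xD\cap V=\{0\}$, because a vector $(v,-v)$ in $C_xD$ has $v\in C_xX$.

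Choose an affine subspace $\Pi\subset U$ through $x$ that is complementary to $T_xS$. The two multiplicities can be computed on the normal slices $\Pi$ and $\Pi\times V$. We restrict to these slices, so that $S$ is replaced by the point $x$.

For a perverse sheaf, the multiplicity of the cotangent space at $x$ is the total dimension of the vanishing cycles at $x$ of any affine function which vanishes at $x$ and whose differential lies on no other component of the characteristic cycle. Let $\xi$ be a general affine function on $\Pi$ vanishing at $x$. Then
$$
(\phi_\xi\rho_*G)_x=(\phi_{\xi\circ\rho}G)_x .
$$
It therefore suffices to show the following. If $Z\ne\{x\}$ is a given irreducible subvariety of $D\cap(\Pi\times V)$ through $x$, then $\{\xi\circ\rho=0\}$ is not a limit at $x$ of hyperplanes tangent to $Z$.

By the theorem of Lê and Teissier [L-T, 2.1.1], these limits form the union of the projective duals of finitely many subvarieties $\Theta\subset\mathbb PC_xZ$. Since $C_xZ\cap V=\{0\}$, the hyperplanes $\{\xi\circ\rho=0\}$ cut out a base point free system on each $\Theta$. By Bertini's theorem, the general one is transverse to a Whitney stratification of $\Theta$. Hence it does not belong to the dual of $\Theta$. ∎

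Corollary 2.2 bounds the restriction of $G$ to $U$. We need the same bound for the alternating part alone, which is sharper by a factor of about two. It does not follow formally, because the equations of $U$ are not invariant.

**Proposition 3.2.** *Let $G$ be an equivariant conic perverse sheaf supported on $D$, and suppose that $G|_U$ is $\mathcal S$-constructible. Then*
$$
\|(G|_U)^-\|\le\|G^-\| .
$$

*Proof.* Denote by $\|\cdot\|_{\mathcal S}$ the part of the sum (4) in which $Z$ is the closure of a stratum of $\mathcal S$. Denote by $\|\cdot\|_{\rm out}$ the part in which $Z\not\subset U$. These parts are disjoint, and each is subadditive on triangles.

*Step 1.* We show that every equivariant conic perverse sheaf $G$ supported on $D$ satisfies
$$
\|(G|_U)^-\|_{\mathcal S}\le\tfrac12\|G\|_{\rm out}+\|G^-\|_{\mathcal S}.\tag{10}
$$
Suppose that $G$ is supported on $U\oplus V'$ with $V'\subset V$, and use induction on $\dim V'$. The case $V'=0$ is clear.

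Otherwise choose a linear form $\ell$ on $V$ that does not vanish on $V'$, and regard it as a function on $U\oplus V$. With the notation of Section 2, there are an exact sequence of equivariant perverse sheaves and a triangle
$$
0\to G_1\to j_!j^*G\to G\to G_0\to0,\qquad G_1[1]\to i^*G\to G_0 .
$$
The induction hypothesis applies to $G_0$ and $G_1$. So the left-hand side of (10) is at most
$$
t^{-1}\bigl(\tfrac12\|G_1\|_{\rm out}+\|G_1^-\|_{\mathcal S}\bigr)+\tfrac12\|G_0\|_{\rm out}+\|G_0^-\|_{\mathcal S}.\tag{11}
$$

Put $\Psi=\psi_\ell G[-1]$. Lemma 2.3(i) gives $\|G_1\|_{\rm out}\le\|\Psi\|_{\rm out}$. The involution acts freely on $\{\ell\ne0\}$. Hence the perverse sheaves $(j_!j^*G)^+$ and $(j_!j^*G)^-$ have the same Euler characteristic at every point, and so the same characteristic cycle. By Lemmas 3.1 and 2.3(i),
$$
\|G_1^-\|_{\mathcal S}\le\|(j_!j^*G)^-\|_{\mathcal S}=\tfrac12\|j_!j^*G\|_{\mathcal S}\le\tfrac12\|\Psi\|_{\mathcal S}.
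$$
The first term of (11) is therefore at most $\frac12t^{-1}\|\Psi\|=\frac12\|\psi_\ell G\|$.

The sheaf $G_0$ is a quotient of $G$ supported on $\{\ell=0\}$. By Lemma 2.3(ii), it follows that
$$
\|\psi_\ell G\|+\|G_0\|_{\rm out}\le\|G\|_{\rm out}.
$$
Finally, $\|G_0^-\|_{\mathcal S}\le\|G^-\|_{\mathcal S}$. This proves (10).

*Step 2.* Now assume that $G|_U$ is $\mathcal S$-constructible. The difference $\chi(G^+_u)-\chi(G_u^-)$ is the alternating trace of $\iota$ on the stalk of $G$ at $(u,0)$. It is therefore an $\mathcal S$-constructible function of $u$. Consequently $m_Z(G^+)=m_Z(G^-)$ unless $Z$ is the closure of a stratum. By Corollary 2.2(iii) and Lemma 3.1,
$$
\|G\|_{\rm out}\le\|G\|-\|G\|_{\mathcal S}=\|\rho_*G\|-\|\rho_*G\|_{\mathcal S}=2\bigl(\|G^-\|-\|G^-\|_{\mathcal S}\bigr).
$$
Substitute this into (10), and note that $\|(G|_U)^-\|_{\mathcal S}=\|(G|_U)^-\|$. ∎

Let $\bar I$ be the mapping cone of $\mathbb Q_X\to I$. Let $A$ be as in Proposition 2.4. Write $I\otimes I=S^2I\oplus\Lambda^2I$. The map
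$$
I\to\Lambda^2I,\qquad a\mapsto a\otimes1-1\otimes a,
$$
vanishes on $\mathbb Q_X$. It therefore factors through a map $\partial:\bar I\to\Lambda^2I$. The factorization is unique, because $H^{-1}(X,\Lambda^2I)=0$. In the same way we obtain $\partial':A\to\Lambda^2I_{X'}$.

**Theorem 3.3.** *There is an $\mathcal S$-constructible complex $E$ such that $\partial$ factors as $\bar I\to E\to\Lambda^2I$, and*
$$
\|E\|\le\|A\|,\qquad\|E\|\le\|\Lambda^2I\| .
$$

*Proof.* *Step 1: definition of $E$.* Let $C'$ be the mapping cone of $\partial$. Put
$$
C={}^p\tau_{\le n-2}C',\qquad J^-={}^p\tau_{\ge n-1}C',\qquad J^+={}^p\tau_{\ge n-1}S^2I .
$$
Define $E$ by a triangle $E\to\Lambda^2I\to J^-$. The octahedral axiom gives the factorization of $\partial$ and a triangle
$$
\bar I\to E\to C.\tag{12}
$$
The map ${}^pH^n\mathbb Q_X\to I[n]$ is onto, so $\bar I\in{}^pD^{\le n-1}$. Hence $E\in{}^pD^{\le n-1}$. Since $J^-\in{}^pD^{\ge n-1}$, every ${}^pH^kE$ injects into ${}^pH^k\Lambda^2I$. This gives the second inequality.

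*Step 2: a perverse sheaf on $D$.* Let $\mathcal I=(I\boxtimes I)|_D$, so that $\mathcal I|_U=S^2I\oplus\Lambda^2I$. In the equivariant derived category, define $G$ by a triangle
$$
G\to\mathcal I\to J^+\oplus J^- ,
$$
where $\iota$ acts on $J^\pm$ by $\pm1$. Then $G|_U={}^p\tau_{\le n-2}S^2I\oplus E$. This complex is $\mathcal S$-constructible, and its alternating part is $E$.

We claim that $G[n-1]$ is perverse. The set $D$ is cut out in $X\times X$ by $n+1$ equations. Hence $\mathcal I$, and with it $G$, lies in ${}^pD^{\ge n-1}$. On $U$ we have $G|_U\in{}^pD^{\le n-1}$.

Off $U$, the stalk of $G$ at $(x,x')\in S\times S'$ is $I_x\otimes I_{x'}$. If it has cohomology in degree $k$, then
$$
k\le2n-\dim S-\dim S',
$$
and the inequality is strict unless $S=S'=S_0$. By (a), the corresponding part of $D\smallsetminus U$ has dimension at most $n-1-k$. Equality is possible only if $S=S'=S_0$ and $k=0$. This proves the claim.

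Proposition 3.2 and Corollary 2.2(iii) now give
$$
\|E\|\le\|G^-\|=\|p_*G^-\|.
$$
It remains to show that $p_*G^-[n-1]$ is a quotient of $A[n-1]$.

*Step 3: a map $A\to p_*G^-$.* By the Künneth formula, $p_*\mathcal I^-=\Lambda^2I_{X'}$. Consider the two composites
$$
A\xrightarrow{\ \partial'\ }\Lambda^2I_{X'}\to p_*\Lambda^2I,\qquad A\to p_*\bar I\xrightarrow{\ \partial\ }p_*\Lambda^2I .
$$
They agree on $I_{X'}$, so they are equal, by the uniqueness argument used for $\partial$. Hence $A$ maps to zero in $p_*J^-$, and $\partial'$ lifts to a map $\alpha:A\to p_*G^-$.

We have $\operatorname{Hom}(A,p_*J^-[-1])=0$ for reasons of perverse degree. Therefore the composite of $\alpha$ with $p_*G^-\to p_*E$ equals the composite $A\to p_*\bar I\to p_*E$.

*Step 4: surjectivity.* Suppose that $\alpha[n-1]$ has a nonzero cokernel. Let $y$ be a general point of a component of its support, let $s$ be the dimension of this component, and put $k=n-1-s$. By the support condition for the image of $\alpha[n-1]$, the map
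$$
\mathcal H^k(A)_y\to\mathcal H^k(p_*G^-)_y\tag{13}
$$
is not onto. The target is a sum of terms coming from pairs $\{x,x'\}$ of distinct points over $y$, and of terms $\mathcal H^k(E)_x$ with $x$ over $y$. One of these terms is nonzero.

Suppose that a pair contributes. By Step 2, $k=0$ and $s=n-1$. By (c), the fibre over $y$ consists of two points of $S_0$. Then (13) is the isomorphism $\mathbb Q^2/\mathbb Q\to\Lambda^2\mathbb Q^2$, which is a contradiction.

Suppose that $\mathcal H^k(E)_x\ne0$. Since $E\in{}^pD^{\le n-1}$, the stratum of $x$ has dimension at most $s$. As $y$ is general, $x$ is a general point of a stratum of dimension $s$. By (b), it is the only point over $y$. Then (13) is the map $\mathcal H^k(\bar I)_x\to\mathcal H^k(E)_x$. This map is onto, because $C\in{}^pD^{\le n-2}$ gives $\mathcal H^k(C)_x=0$. This is again a contradiction. ∎

## 4. Proof of Theorem 0.2

For a cone $X\subset U$, let $K_X$ be the constant sheaf of $U\smallsetminus X$, extended by zero. Put
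$$
Q_X=\frac{1+t\|\mathbb Q_X\|}{1+t}.
$$
Suppose that $X\ne U$. Then $\mathbb Q_X\in{}^pD^{<\dim U}$, so the triangle $\mathbb Q_X[-1]\to K_X\to\mathbb Q_U$ has zero connecting maps in perverse cohomology. Thus
$$
\|K_X\|=(1+t)Q_X.
$$
By Corollary 2.2(i), $Q_X$ is a Laurent polynomial with nonnegative coefficients. For $X=U$ we have $K_X=0$ and $Q_X=1$.

In the next two statements we keep the assumptions and notation of Section 3. The following lemma is a form of the non-canonical functoriality of intersection complexes [B-B-F-G-K], [We]. We use it as relatively injective objects are used in Adams resolutions.

**Lemma 4.1.** *Let $F$ be a composition factor of some ${}^pH^k\mathbb Q_X$. Then the unit map $F\to I\otimes F$ has a left inverse.*

*Proof.* First we show that $F$ is a direct summand of a shift of $g_*\mathbb Q_M$, for some projective map $g:M\to X$ with $M$ smooth and connected. In fact, this holds for the composition factors of ${}^pH^k(g_*\mathbb Q_M)$ for every projective map $g:M\to X$.

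For smooth $M$ this is the decomposition theorem [B-B-D], [dC-M]. In general, take a resolution $\nu:\widetilde M\to M$ which is an isomorphism outside a nowhere dense closed subset $M_1$. Then use the triangle
$$
\mathbb Q_M\to\nu_*\mathbb Q_{\widetilde M}\oplus\mathbb Q_{M_1}\to\nu_*\mathbb Q_{\nu^{-1}M_1}
$$
and induction on $\dim M$.

By the projection formula, it now suffices to find a left inverse of $\mathbb Q_M\to g^*I$ for smooth connected $M$. Let $\pi:\widetilde X\to X$ be a resolution. By the decomposition theorem, $\mathbb Q_X\to\pi_*\mathbb Q_{\widetilde X}$ factors through the unit of $I$. Choose a smooth variety $M'$ and a proper, generically finite surjection $h:M'\to M$ such that $g\circ h$ lifts to $\widetilde X$. The composite
$$
\mathbb Q_M\to g^*I\to g^*\pi_*\mathbb Q_{\widetilde X}\to h_*\mathbb Q_{M'}\to\mathbb Q_M ,
$$
whose last arrow is the Gysin map, is multiplication by $\deg h$. ∎

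**Proposition 4.2.** *We have $\|\bar I\|\le\|E\|\,Q_X$.*

*Proof.* Let $F_1,\dots,F_m$ be the composition factors of all the ${}^pH^k\mathbb Q_X$, each shifted to its degree $k$. Then $\mathbb Q_X$ is an iterated extension of the $F_a$, and $\sum\|F_a\|=\|\mathbb Q_X\|$.

Let $F$ be one of them, and let $r:I\otimes F\to F$ be a left inverse of the unit. Then $I\otimes F\to\bar I\otimes F$ is a split epimorphism. Consider the composite
$$
\bar I\otimes F\xrightarrow{\ \partial\otimes 1\ }I\otimes I\otimes F\xrightarrow{\ 1\otimes r\ }I\otimes F\to\bar I\otimes F .
$$
It is the identity. To see this, precompose it with the split epimorphism. The term $a\otimes1$ of $\partial$ gives that epimorphism back, and the term $1\otimes a$ gives zero.

Since $\partial$ factors through $E$, the triangle (12) splits after tensoring with $F$:
$$
E\otimes F\cong(\bar I\otimes F)\oplus(C\otimes F).
$$
By Lemma 1.1 and Corollary 2.2(ii),
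$$
\|\bar I\|+\|C\|\preceq\sum_a\bigl(\|\bar I\otimes F_a\|+\|C\otimes F_a\|\bigr)=\sum_a\|E\otimes F_a\|\preceq\|E\|\,\|\mathbb Q_X\| .
$$
The triangle (12) also gives $\|\bar I\|\preceq\|E\|+t\|C\|$. Therefore
$$
(1+t)\|\bar I\|\preceq\|E\|+t\bigl(\|C\|+\|\bar I\|\bigr)\preceq(1+t)\,\|E\|\,Q_X ,
$$
which is the assertion. ∎

**Theorem 4.3.** *Let $X\subset U$ be any cone such that $\mathbb PX$ is nonempty and has degree $d$. Then*
$$
Q_X\le\frac1{1-(d-1)t},\qquad\text{equivalently}\qquad\|\mathbb Q_X\|\preceq\frac d{1-(d-1)t}.
$$

*Proof.* The case $X=U$ is trivial. Suppose next that $X\ne U$ is irreducible.

The complexes $\bar I$ and $A$ have the same stalk at the origin, because $X\cap V=\{0\}$. Let $B$ be its Poincaré polynomial. By Corollary 2.2(i),
$$
\|\bar I\|=B+(1+t)R,\qquad\|A\|=B+(1+t)R',\qquad R,R'\ge0 .\tag{14}
$$
We have $\|\mathbb Q_X\|\preceq\|I\|+t\|\bar I\|$ and $\|I\|=\|I_{X'}\|$. So the equality in (8) gives
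$$
(1+t)Q_X\preceq1+t\|I\|+t^2\|\bar I\|=(1+t)\mu+t^2\bigl(\|\bar I\|-\|A\|\bigr).
$$
That is,
$$
Q_X\le\mu+t^2(R-R').\tag{15}
$$
By Proposition 4.2 and Theorem 3.3, $R\le\|\bar I\|\le\|A\|\,Q_X$. Hence
$$
Q_X\le\mu+t^2\|A\|\,Q_X .
$$
By (8), the series $1/(1-(d-1)t)$ satisfies the opposite inequality. The difference
$$
\Delta=\frac1{1-(d-1)t}-Q_X
$$
therefore satisfies $\Delta\ge t^2\|A\|\Delta$. The polynomial $t^2\|A\|$ has nonnegative coefficients and only positive powers of $t$. Induction on the exponent gives $\Delta\ge0$.

For reducible $X$, use induction on the number of components. Divide the components into two groups, so that $X=X_1\cup X_2$ and $d=d_1+d_2$. Then $K_X=K_{X_1}\otimes K_{X_2}$, and Corollary 2.2(ii) gives $Q_X\le(1+t)Q_{X_1}Q_{X_2}$. Writing $q_e=1-(e-1)t$, we conclude by the identity
$$
\frac1{q_d}-\frac{1+t}{q_{d_1}q_{d_2}}=\frac{d_1d_2\,t^2}{q_d\,q_{d_1}q_{d_2}}\ \ge0 .\qquad∎\tag{16}
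$$

We can now prove Theorem 0.2. Identify $\mathbb C^N$ with the hyperplane $\{x_0=1\}$ in $U=\mathbb C^{N+1}$. Let $\widehat X_a\subset U$ be the cone over the projective closure of $X_a$, and let $\widehat X=\bigcap_a\widehat X_a$.

The sheaf $\mathbb Q_{\widehat X}$ is the tensor product of the sheaves $\mathbb Q_{\widehat X_a}$. By Corollary 2.2(ii) and Theorem 4.3,
$$
\|\mathbb Q_{\widehat X}\|\preceq\prod_a\frac{d_a}{1-(d_a-1)t}.
$$
By (1), this says that $Q_{\widehat X}\le1+\sum_i\beta_it^{i+1}$. Finally,
$$
H^{i+1}(\{x_0=1\},K_{\widehat X})=H^{i+1}(\mathbb C^N,X_1\cap\dots\cap X_r)=\widetilde H^i(X_1\cap\dots\cap X_r).
$$
So (2) follows from Corollary 2.2(iv). ∎

## 5. Projective varieties and the case of equality

*Proof of Theorem 0.3.* (i) A general hyperplane $H$ is transverse to a Whitney stratification of $X$. It therefore gives a Gysin sequence
$$
H^{i-2}(X\cap H)\to H^i(X)\to H^i(X\smallsetminus H).
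$$
The section $X\cap H$ has degree at most $d$. By (3), $b_0(X)\le d$ and $b_1(X)\le(d-1)^2$. For $i\ge2$, induction on $i$ gives
$$
b_i(X)\le d^{i-1}+(d-1)^{i+1}\le d^{i+1}.
$$
The affine variety $X\smallsetminus H$ has no cohomology above degree $n$. Its total Betti number is therefore at most
$$
1+\sum_{k=1}^{n+1}(d-1)^k\le1+d^{n+1}-d^n .
$$
The bound on $\sum b_i(X)$ follows by induction on $n$, the case $n=0$ being clear.

(ii) The preimages $\widehat S$ of the strata form a Whitney stratification of the punctured cone over $X$, with the same complex links. The normal Morse functor along $\widehat S$, shifted by $-\dim\widehat S$, is exact on perverse sheaves. Hence the multiplicity of the conormal space of $\widehat S$ in $\operatorname{Ch}({}^pH^k\mathbb Q_{\widehat X})$ is $\tilde b_{k-\dim\widehat S-1}(L_S)$.

By (4), the sum in (ii) is the coefficient of $t^i$ in $\|\mathbb Q_{\widehat X}\|$, with the nonnegative contribution of the vertex omitted. Theorem 4.3 completes the proof. ∎

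For $i=0$, any $d$ disjoint affine subspaces give equality in (3). In higher degrees the situation is rigid.

**Theorem 5.1.** *Let $X\subset\mathbb C^N$ have degree $d\ge2$. If $b_i(X)=(d-1)^{i+1}$ for some $i\ge1$, then $X$ is an irreducible hypersurface in an affine subspace of $\mathbb C^N$.*

*Proof.* Replace $X$ by the cone over its projective closure, of dimension $n$. We use the notation of the proof of Theorem 4.3, and denote the coefficient of $t^k$ by a subscript $k$. It suffices to show that $\Delta_k>0$ for all $k\ge2$, unless $X$ is irreducible and spans a space of dimension $n+1$.

For reducible $X$ this follows from (16). So suppose that $X$ is irreducible and spans a space of dimension at least $n+2$.

A general curve section of $\mathbb PX$ is then not planar. Its secant variety has dimension three, so its general plane projection is not injective. Hence the points of $X'$ with two preimages form a set of dimension $n-1$, and $\|A\|_0>0$.

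From (8), (14) and (15) we obtain
$$
\Delta\ge t^2\bigl(\|A\|\Delta+\varepsilon\bigr),\qquad
\varepsilon=\bigl(\|A\|Q_X-\|\bar I\|\bigr)+B+tR+R' .
$$
The four summands of $\varepsilon$ are $\ge0$, and by Theorem 4.3 no negative powers of $t$ occur. Since $\Delta_{k+2}\ge\|A\|_0\Delta_k$, it is enough to prove that $\varepsilon_0>0$ and $\varepsilon_1>0$.

First, $\varepsilon_0\ge B_0+R_0'=\|A\|_0>0$.

Next, $B_0=0$, because $\mathcal H^0(I)_0=H^0(X,I)=\mathbb Q$. So if $\|\bar I\|_0>0$, then $\varepsilon_1\ge R_0>0$.

Suppose finally that $\|\bar I\|_0=0$. The simple object $I[n]$ is a composition factor of ${}^pH^nS^2I$. Together with Theorem 3.3, this gives
$$
\|E\|\le\|\Lambda^2I\|\le\|I\otimes I\|-\|I\|\le\|\bar I\otimes I\|\le\|\bar I\|\,\|I\| .
$$
Thus $\|E\|_0=0$. Since $Q_X=1+(d-1)t+\cdots$, Proposition 4.2 yields
$$
\|\bar I\|_1\le\|E\|_1\le\|A\|_1<\bigl(\|A\|Q_X\bigr)_1 .
$$
Hence $\varepsilon_1>0$ in this case too. ∎
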